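\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\bg}{\mathbf g}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lm}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Rc}{\mathring R}
\newcommand{\dv}{\operatorname{div}}
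\newcommand{\Span}{\operatorname{span}}

\numberwithin{equation}{section}

\begin{document}

\begin{center}
\begin{large}
\textbf{Bifurcation and Secondary Bifurcation of Kaluza--Klein Black Holes:\\
Vacuum Solutions with Only Two Killing Fields}
\end{large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The rigidity theorem provides a rotating stationary vacuum black hole with two Killing fields. In more than four dimensions it has been an open question whether two is the true minimum. The question is answered here, for every $p\geq1$, for spacetimes asymptotic to the product of four-dimensional Minkowski space and a flat $p$-torus. The $p$ side lengths of the torus serve as bifurcation parameters.

When every side has the Gregory--Laflamme length, the equations linearized about the uniform black brane have $p$ independent solutions. It is shown that $2^p$ sheets of stationary black holes pass through this point. All are real-analytic and have a connected, non-degenerate horizon. One sheet, which meets the others in secondary bifurcations, carries all $p$ modes at once. Its generic members have exactly two Killing fields, a time translation and one rotation.

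The non-rotating members of that sheet are static black holes which break all the translations of the torus. For $p=1$ this proves the existence of non-uniform black strings, previously known from formal expansions and numerical computation. The corresponding question for asymptotically flat spacetimes is not settled here.
\end{abstract}

\begin{small}
\emph{Keywords:} black-hole rigidity, Kaluza--Klein black holes, non-uniform black strings, Gregory--Laflamme mode, secondary bifurcation, Lyapunov--Schmidt reduction, symmetry-breaking.

\emph{2020 Mathematics Subject Classification:} 83C57, 83E15, 53C25, 35B32, 37G40.
\end{small}

\section{Introduction}
The question of how few symmetries a stationary vacuum black hole can have in dimension $D\geq5$ was raised by Reall \cite{Reall}. He conjectured that some have only two commuting Killing fields, although the explicit solutions all have more. The rigidity theorem \cite{HIW,MI} later showed that an analytic, rotating, non-degenerate black hole has at least two. The gap between what this theorem guarantees and what the examples possess is present both for asymptotically flat spacetimes and for those whose extra dimensions form a torus; see the survey \cite{HI}.

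Here we close the gap in the second case. \emph{In every dimension $D=4+p\geq5$ there are stationary vacuum black holes, asymptotic to $\R^{1,3}\times\T^p$, whose algebra of Killing fields is two-dimensional.} The same construction yields static black holes which are not invariant under any continuous translation of the torus. Both assertions are contained in Theorem \ref{thm:main}.

There has long been evidence for such solutions. The negative mode of the Riemannian Schwarzschild metric \cite{GPY} gives a static perturbation of the black string at the threshold of the Gregory--Laflamme instability \cite{GL}. Gubser \cite{Gubser} continued it formally, and Wiseman \cite{Wiseman} numerically, to a branch of non-uniform strings. Tori are treated by such methods in \cite{KS,DSW}, and rotating strings in \cite{KKR}. Perturbative and numerical evidence for Reall's conjecture is given in \cite{EHNO,DFMRS}.

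The rigorous results known to us are of a different kind. Collingbourne \cite{Coll} proved that the five-dimensional black string is linearly unstable. Katona and Lucietti \cite{KL} found black holes with a single axial symmetry in supergravity; these are charged and degenerate. With a negative cosmological constant, symmetry can be removed through the data at infinity \cite{CDK}. Closest to the present work, Delay \cite{Delay} has recently obtained a symmetry-breaking bifurcation from nine-dimensional anti-de Sitter black holes whose horizon has a B\"ohm metric as a factor. We know of no earlier existence proof for a non-uniform vacuum black string or brane, static or rotating.

The method comes from the study of hydroelastic waves by Baldi and Toland \cite{BT}. At a double eigenvalue they note that each bifurcation equation vanishes identically when its own mode is absent. They divide by the amplitude of that mode and solve what is left for two physical parameters. This produces solutions which have lost the symmetries of both modes. We do the same with $p$ modes and the $p$ side lengths of the torus. (For $p=1$ this step is the argument of \cite{CR}.)

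Two other devices are borrowed. One is the DeTurck gauge, applied to black holes in \cite{HKW}. The other is the representation of a rotating black hole by a complex metric \cite{BMY}, which was combined with the implicit function theorem in \cite{CDK}. What remains is to find a formulation in which rotation is a small perturbation all the way to infinity, to determine the kernel without assuming spherical symmetry, and to prove that no unexpected Killing field survives.

\subsection*{Physical Problem}
Fix $p\geq1$. Let $y=(y_1,\dots,y_p)$ be coordinates on $\T^p=(\R/2\pi\Z)^p$ and let $(\theta,\ph)$ be polar coordinates on $S^2$. For $\lm\in(0,\infty)^p$, the metric $\sum_j\lm_j^{-1}dy_j^2$ makes $\T^p$ a torus with sides $2\pi/\sqrt{\lm_j}$. Our spacetimes are real-analytic Lorentzian metrics $\bg$ on
\[
\mM=\{(T,X)\in\R^2:\ X^2-T^2>-q_0\}\times S^2\times\T^p,\qquad q_0>0.
\]
On the exterior $\mE=\{X>|T|\}$ we define $t\in\R$ and $r>1$ by
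\[
X\pm T=\sqrt{r-1}\;e^{(r\pm t)/2}.
\]
The following properties are required.

\textbf{Horizon.} The field $\pa_t=\frac12(X\pa_T+T\pa_X)$ is Killing, and the hypersurfaces $X=\pm T$ form a bifurcate Killing horizon for it. The surface gravity is then $1/2$, which fixes the unit of length.

\textbf{Causality.} The slices $t=\text{const}$ are Cauchy surfaces of $\mE$. Moreover $\mE$ is the domain of outer communications: it is the intersection of the chronological past and future of the part of $\mE$ where $r$ is large.

\textbf{Infinity.} For some $\Om\in\R$ the field $\pa_t-\Om\pa_\ph$ is Killing. If $x\in\R^3$ has polar coordinates $(r,\theta,\ph+\Om t)$, then in the coordinates $(t,x,y)$
\begin{equation}\label{asymp}
\pa^k\Big(\bg+dt^2-|dx|^2-\sum_j\lm_j^{-1}dy_j^2\Big)=O(r^{-3/4-k}),\qquad k=0,1,2.
\end{equation}
Thus $\pa_t-\Om\pa_\ph$ is the time translation at infinity, and $\Om$ is the angular velocity of the horizon.

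\subsection{The Black-Hole Problem}
A \emph{stationary Kaluza--Klein black hole} is a metric with these properties and with $\Ric(\bg)=0$. The basic examples are the products of a Kerr metric with a flat torus. They have at least $p+2$ Killing fields, and we seek solutions with fewer.

\begin{remark*}
It matters that the compact factor is a torus. The product of a Kerr metric with a K3 surface has only two Killing fields, but only because the compact factor has no symmetry to break. Here all the translations $\pa_{y_j}$ are symmetries of the conditions at infinity.
\qed\end{remark*}

\subsection{Bifurcation Picture}
We describe the outcome informally. The precise statements are Theorems \ref{thm:sheets} and \ref{thm:main}.

There are a number $\mu>0$ and a spherically symmetric tensor $H$ such that $H\cos y_j$ solves the linearized equations when $\lm_j=\mu$. At $\lm^*=(\mu,\dots,\mu)$ these $p$ tensors span the kernel. If $\e_1,\dots,\e_p$ are their amplitudes, the problem reduces to $p$ scalar equations of the form
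\[
\e_j\,\Psi_j(\e,\lm,\Om)=0,\qquad \Psi_j(0,\lm,0)=\lm_j-\mu .
\]
Choosing one factor to vanish in each equation gives $2^p$ sheets of solutions.

When $p=2$, for example, there is a sheet of uniform solutions, a sheet which varies only with $y_1$, and a sheet which varies only with $y_2$. The fourth sheet bifurcates from the last two and varies with both. In general, $\e_j\neq0$ destroys the Killing field $\pa_{y_j}$, and $\Om\neq0$ destroys two of the three rotations.

\section{Mathematical formulation}
Let $M=\R^2\times S^2$, and write points of $\R^2$ as $X+iY=\sqrt{r-1}\,e^{(r+i\tau)/2}$, where $r\geq1$ and $\tau\in\R/4\pi\Z$. With $V=1-1/r$, the Riemannian Schwarzschild metric is
\[
g_M=V\,d\tau^2+V^{-1}dr^2+r^2g_{S^2}=4r^{-1}e^{-r}(dX^2+dY^2)+r^2g_{S^2}.
\]
It is complete, analytic and Ricci-flat. The function $r$ and the form $(r-1)\,d\tau=2e^{-r}(X\,dY-Y\,dX)$ are analytic on $M$. On $N=M\times\T^p$ put
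\[
g_\lm=g_M+\sum_j\lm_j^{-1}dy_j^2 .
\]
Its Levi-Civita connection $\nabla$ does not depend on $\lm$.

A complex-valued tensor field is called \emph{invariant} if it is preserved by the flows of $\pa_\tau$ and $\pa_\ph$. An invariant symmetric 2-tensor $h$ is called \emph{admissible} if it is preserved by each of the reflections
\begin{equation}\label{refl}
(\tau,\ph)\mapsto(-\tau,-\ph),\qquad\theta\mapsto\pi-\theta,\qquad y_j\mapsto-y_j\quad(1\le j\le p),
\end{equation}
and if its pull-back by $\tau\mapsto-\tau$ is its complex conjugate. Then $h_{\tau\ph}$ is imaginary, the other off-diagonal components with an index $\tau$ or $\ph$ vanish, and all remaining components are real.

Let $[h]$ be the mean of $h$ over $\T^p$. For $r\geq2$ we take components in the coordinates $(\tau,x,y)$, where now $x\in\R^3$ has polar coordinates $(r,\theta,\ph)$. For $m\geq0$ let $\mC^k_m$ be the space of invariant tensors of a given type with finite norm
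\[
\|h\|_{C^{k,1/2}(r\leq3)}+\sup_{R\geq2}R^m\big\|[h](R\,\cdot)\big\|_{C^{k,1/2}(1\leq|x|\leq2)}
+\big\|e^{r/2}(h-[h])\big\|_{C^{k,1/2}(r\geq2)}.
\]
Thus the mean decays like $r^{-m}$ and the rest decays exponentially. Differentiation is bounded from $\mC^{k+1}_m$ to $\mC^k_{m+1}$, and multiplication is bounded from $\mC^k_m\times\mC^k_{m'}$ to $\mC^k_{m+m'}$. Fix $\delta=3/4$ and define the real Banach spaces
\[
\mX=\{h\in\mC^3_\delta:\ h\text{ admissible}\},\qquad
\mY=\{h\in\mC^1_{\delta+2}:\ h\text{ admissible}\}.
\]

\begin{lemma}\label{lemma:rough}
Suppose that $\min_j\lm_j>1/4$ and $k\in\{0,1\}$. On tensors of any type, the operator $\nabla^*\nabla$ of $g_\lm$ is an isomorphism from $\mC^{k+2}_\delta$ to $\mC^k_{\delta+2}$.
\end{lemma}

\begin{proof}
If $\nabla^*\nabla h=0$, then $|h|^2$ is subharmonic and tends to zero, so $h=0$. To solve $\nabla^*\nabla h=f$ we use two barriers. Since $\Delta u=r^{-2}(r^2Vu')'$ for functions of $r$,
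\begin{equation}\label{barriers}
\Delta r^{-\delta}\leq-\delta(1-\delta)\,r^{-\delta-2},\qquad\Delta e^{-r/2}\leq\tfrac14e^{-r/2}.
\end{equation}

Suppose first that $f=[f]$, and solve the Dirichlet problems on $\{r\leq R\}$. By Kato's inequality and \eqref{barriers}, the solutions are bounded by $C\|f\|r^{-\delta}$, uniformly in $R$. A subsequence converges to an invariant solution independent of $y$. Schauder estimates on rescaled annuli in $\R^3$ place it in $\mC^{k+2}_\delta$.

Suppose next that $[f]=0$. The semigroup $e^{-s\nabla^*\nabla}$ is the product of the heat semigroups of the two factors. On functions of mean zero, that of the torus has $L^\infty$ norm at most $Ce^{-s\min\lm_j}$. By Kato's inequality and \eqref{barriers}, that of $M$ takes a tensor bounded by $e^{-r/2}$ to one bounded by $e^{s/4}e^{-r/2}$. Hence $h=\int_0^\infty e^{-s\nabla^*\nabla}f\,ds$ is an invariant solution with $[h]=0$ and $|h|\leq C\|f\|e^{-r/2}$. Schauder estimates on unit balls complete the proof.
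\end{proof}

\section{The equations}
A \emph{complex metric} is a non-degenerate, complex-valued, symmetric 2-tensor. Its connection and curvature are given by the usual formulae. For two such metrics put
\[
W(g,\hat g)^c=g^{ab}\big(\Gamma(g)^c_{ab}-\Gamma(\hat g)^c_{ab}\big),\qquad
E(g,\hat g)=2\,\Ric(g)-\mL_{W(g,\hat g)}\,g .
\]
Rotation is introduced by an automorphism of the complexified tangent bundle. Let
\[
\Theta=d\tau\otimes\pa_\ph,\qquad\omega(r)=1-r^{-3},\qquad P=\Id-i\Om\,\omega\,\Theta .
\]
Then $P$ is analytic on $N$, and it is invertible because $\Theta^2=0$. Write $P^*k=k(P\,\cdot,P\,\cdot)$, which amounts to replacing $d\ph$ by $d\ph-i\Om\omega\,d\tau$. The equation to be studied is
\begin{equation}\label{F}
F(h,\lm,\Om):=(P^{-1})^*E\big(P^*(g_\lm+h),\,P^*g_\lm\big)=0,\qquad h\in\mX.
\end{equation}
Since $|\pa_\ph|$ is unbounded, $P$ is not uniformly close to the identity. The next lemma removes this difficulty. For $r>1$ let
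\[
Q=\Id+i\Om\,r^{-3}\Theta,\qquad S=\Id-i\Om\,\Theta,\qquad\text{so that }P=QS .
\]

\begin{lemma}\label{lemma:Q}
On $\{r>1\}$ the value of $F$ is unchanged when $P$ is replaced by $Q$. Near any point $(0,\lm,0)$, $F$ is a real-analytic map from $\mX\times\R^p\times\R$ to $\mY$.
\end{lemma}

\begin{proof}
For real $\kappa$, the local diffeomorphism $(\tau,\ph)\mapsto(\tau,\ph+\kappa\tau)$ acts on invariant tensors as $(\Id+\kappa\Theta)^*$. So, on invariant tensors, this action commutes with every operator built from metrics, their inverses, their connections and their curvatures. At each point this is an identity between rational functions of $\kappa$. It therefore holds for $\kappa=-i\Om$ too. Thus $E(S^*g,S^*\hat g)=S^*E(g,\hat g)$, which gives the first assertion.

We now use $P$ for $r\leq3$ and $Q$ for $r\geq2$. In the latter region $\pa^k(Q-\Id)=O(|\Om|\,r^{-2-k})$, so both $Q^*(g_\lm+h)$ and $Q^*g_\lm$ differ from a constant metric by an element of $\mC^3_\delta$. Each term of $E$ contains one second derivative or two first derivatives of these metrics. Its coefficient is a polynomial in the metrics and their inverses. Analyticity with values in $\mC^1_{\delta+2}$ now follows from the multiplication property and a Neumann series. Finally, $P$ is preserved by \eqref{refl} and is conjugated by $\tau\mapsto-\tau$. Hence $F$ preserves admissibility.
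\end{proof}

\section{A further simplification}
We show here that it is enough to solve \eqref{F}. In this section $\lm^*$ is any point with $\min_j\lm_j^*>1/4$. We suppose that $(h,\lm,\Om)$ solves \eqref{F} and is sufficiently close to $(0,\lm^*,0)$, and we put $g=P^*(g_\lm+h)$.

\begin{lemma}\label{lemma:gauge}
The complex metric $g$ is real-analytic on $N$, and $\Ric(g)=0$.
\end{lemma}

\begin{proof}
Let $W=W(g,P^*g_\lm)$. The contracted Bianchi identity, applied to $2\,\Ric(g)=\mL_Wg$, gives
\[
(\Delta_g+\Ric(g))\,W=0,
\]
where $\Delta_g$ is the trace of the second covariant derivative of $g$. As in Lemma \ref{lemma:Q}, for $r\geq2$ we may replace $P$ by $Q$ throughout when computing $PW$, or the operator $P(\Delta_g+\Ric(g))P^{-1}$ on invariant vector fields. It follows that $PW\in\mC^2_{\delta+1}\subset\mC^2_\delta$. It also follows that this operator, from $\mC^2_\delta$ to $\mC^0_{\delta+2}$, is close in norm to the operator $-\nabla^*\nabla$ of $g_{\lm^*}$. By Lemma \ref{lemma:rough} it is injective. So $W=0$ and $\Ric(g)=0$.

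Written with $P$ for $r<3$ and with $Q$ for $r>2$, \eqref{F} is an analytic quasilinear system for $h$. Its principal part is scalar and close to that of $\nabla^*\nabla$. It is therefore strongly elliptic as a system for $(\mathrm{Re}\,h,\mathrm{Im}\,h)$, and solutions of class $C^{3,1/2}$ of such systems are analytic \cite{Morrey}.
\end{proof}

\begin{lemma}\label{lemma:wick}
The substitution $Y=iT$, which on $\mE$ is $\tau=it$, turns $g$ into a stationary Kaluza--Klein black hole $\bg$ with parameters $\lm$ and $\Om$. The field $\pa_\ph$ is Killing for $\bg$.
\end{lemma}

\begin{proof}
Put $q=X^2+Y^2$, $\alpha=X\,dX+Y\,dY$ and $\beta=X\,dY-Y\,dX$. Expanding in powers of $X\pm iY$ and using invariance under rotations of $\R^2$, we find that
\[
g=A\,(dX^2+dY^2)+B_1\alpha^2+B_2\,\alpha\beta+\alpha\,\eta_1+\beta\,\eta_2+\gamma .
\]
Here $A,B_1,B_2$ are functions, $\eta_1,\eta_2$ are 1-forms and $\gamma$ is a 2-tensor on $S^2\times\T^p$. All depend analytically on $q\in(-q_0,\infty)$, for some $q_0>0$. By admissibility $B_2$ and $\eta_2$ are imaginary and the others are real. After the substitution, $q=X^2-T^2$ and $\alpha$ are real and $\beta=i(X\,dT-T\,dX)$ is imaginary. So $\bg$ is a real analytic tensor on $\mM$, preserved by $\pa_t$ and $\pa_\ph$.

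At $X=T=0$ we have $\bg=A(dX^2-dT^2)+\gamma$, which is Lorentzian. The flow of $\pa_t$ carries every point with $|q|$ small close to this set. It carries every point with $q>0$ to $T=0$, where $\det\bg=-\det g\neq0$. Hence, after $q_0$ is decreased, $\bg$ is Lorentzian on $\mM$. Near $X=T=0$, $g$ and $\bg$ are restrictions of one holomorphic metric. So $\Ric(\bg)=0$ there, and by analyticity everywhere.

\emph{Horizon.} Where $q=0$ we have $\bg(\pa_t,\cdot)=\frac12A\,(T\,dX-X\,dT)$. Thus $\pa_t$ is both tangent and normal to $X=\pm T$, and it vanishes where these hypersurfaces cross.

\emph{Causality.} The forms $d\tau$ and $dr$ are fixed by $P^*$. With \eqref{refl}, this gives on $\mE$
\[
\bg^{-1}(dt,dt)=-V^{-1}(1+o(1)),\quad\bg^{-1}(dr,dr)=V(1+o(1)),\quad\bg^{-1}(dt,dr)=0,
\]
where $o(1)$ is uniformly small with $\|h\|$. If $r_*=r+\log(r-1)$, then $dt\pm\frac12dr_*$ are timelike. So $t$ is monotone on causal curves and $|dr_*/dt|\leq2$. Such curves stay in a compact set while $t$ is bounded, and therefore the slices are Cauchy surfaces.

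The timelike fields $-V\operatorname{grad}t\pm\frac12\operatorname{grad}r$ join each point of $\mE$ to large $r$, in the future and in the past. The connected null hypersurfaces $T=\pm X$ can be crossed by future-directed timelike curves only in the direction of increasing $T\mp X$. Hence no point outside $\mE$ is joined to $\mE$ in both directions.

\emph{Infinity.} Since $S^*d\ph=d\ph-i\Om\,d\tau=d(\ph+\Om t)$, the components of $\bg$ in the coordinates of \eqref{asymp} are those of $Q^*(g_\lm+h)$ with $d\tau=i\,dt$. This gives \eqref{asymp}.
\end{proof}

\section{The linearized equation}
Let $(\Rc h)_{ab}=R_{acbd}h^{cd}$, with the sign for which $\Rc$ takes the metric to its Ricci tensor. Because $g_\lm$ is Ricci-flat, the standard linearization of the Ricci tensor \cite[1.174]{Besse} gives the first two of the identities
\begin{equation}\label{lin}
F(0,\lm,0)=0,\qquad d_hF(0,\lm,0)=L_\lm:=\nabla^*\nabla-2\Rc,\qquad\pa_\Om F(0,\lm,0)=0 .
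\end{equation}
For the third, note that $W=0$ when $h=0$. Moreover, with $\tau=it$, $Q^*g_M$ agrees to first order in $\Om$ with the Kerr metric of mass $1/2$ and rotation parameter $\Om$.

On components with a torus index, $L_\lm$ is just $\nabla^*\nabla$. On components tangent to $M$ it is
\[
\Delta_L-\sum_j\lm_j\pa_{y_j}^2,
\]
where $\Delta_L=\nabla^*\nabla-2\Rc$ is the Lichnerowicz operator of $g_M$. The facts we need about $\Delta_L$ are familiar in the physics literature \cite{GPY}. We prove them in the form required.

Until Section \ref{multiple}, $h$ is a real invariant symmetric tensor on $M$, preserved by the first two reflections in \eqref{refl}, with $\nabla h$ and $h/r$ in $L^2$. Put
\[
I(h)=\int_M\big(|\nabla h|^2-2\langle\Rc h,h\rangle\big).
\]
Such a tensor is the sum of three parts: a multiple of $g_M$, a spherically symmetric trace-free tensor, and a trace-free tensor whose average over $SO(3)$ is zero. This splitting is preserved by $\Delta_L$ and is orthogonal for $I$ and in $L^2$.

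Take the orthonormal frame $e_0=V^{-1/2}\pa_\tau$, $e_1=V^{1/2}\pa_r$, and $e_A$ tangent to $S^2$. Then $h_{01}=0$, and we write
\[
h_{00}=a,\quad h_{11}=b,\quad h_{AB}=c\,\delta_{AB}+k_{AB},\quad h_{1A}=\xi_A,\quad h_{0A}=\zeta_A,
\]
with $k$ trace-free. The curvature operator is diagonal in this frame. The sectional curvature is $r^{-3}$ on the planes tangent to $\R^2$ and to $S^2$, and $-\frac12r^{-3}$ on the mixed planes. If $h$ is trace-free, put $u=2c$ and $v=(b-a)/2$. Then
\begin{equation}\label{curv}
\begin{gathered}
a^2+b^2+2c^2=u^2+2v^2,\qquad b-c=v-u,\\
2r^3\langle\Rc h,h\rangle=4(u^2-v^2)+2|\xi|^2+2|\zeta|^2-2|k|^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:nonsph}
Suppose that $h\neq0$ is a multiple of $g_M$, or is trace-free with zero average over $SO(3)$. Then $I(h)>0$.
\end{lemma}

\begin{proof}
In the first case $\Rc h=0$ and the claim is clear. In the second, let $D$, $\dv$, $\|\cdot\|$ and $(\cdot,\cdot)$ denote the connection, divergence, $L^2$ norm and $L^2$ product of the unit sphere. The derivatives along $S^2$ are
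\begin{gather*}
r\nabla_Ah_{00}=D_Aa,\qquad r\nabla_Ah_{01}=-\sqrt V\zeta_A,\qquad r\nabla_Ah_{0B}=D_A\zeta_B,\\
r\nabla_Ah_{11}=D_Ab-2\sqrt V\xi_A,\qquad
r\nabla_Ah_{1B}=D_A\xi_B+\sqrt V\big((b-c)\delta_{AB}-k_{AB}\big),\\
r\nabla_Ah_{BC}=D_Ac\;\delta_{BC}+D_Ak_{BC}+\sqrt V(\delta_{AB}\xi_C+\delta_{AC}\xi_B).
\end{gather*}
Square these, integrate by parts, and use \eqref{curv} with $1/r=1-V$. For each $r>1$,
\begin{align*}
r^2\int_{S^2}\Big(\sum_A&|\nabla_Ah|^2-2\langle\Rc h,h\rangle\Big)\\
={}&\|Du\|^2+2\|Dv\|^2+4V\|v-u\|^2-4(1-V)\big(\|u\|^2-\|v\|^2\big)\\
&+2\|D\xi\|^2+(12V-2)\|\xi\|^2+8\sqrt V\,(v-u,\dv\xi)\\
&+\|Dk\|^2+2\|k\|^2+8\sqrt V\,(\dv k,\xi)\\
&+2\|D\zeta\|^2+(4V-2)\|\zeta\|^2 .
\end{align*}
We show that the sum of the four lines on the right is non-negative.

The fourth line is non-negative, because $\|D\zeta\|\geq\|\zeta\|$ for all 1-forms on $S^2$. For trace-free symmetric tensors on $S^2$, the Weitzenb\"ock formula reads $\|Dk\|^2+2\|k\|^2=2\|\dv k\|^2$. So the third line is at least $-8V\|\xi\|^2$.

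By the symmetries, $\xi=Df$ for a function $f$ of mean zero, and $u,v,f$ are axisymmetric and even about the equator. The functions $u$ and $v$ also have mean zero. Thus all three contain only spherical harmonics of degree at least 2, and
\[
\|Du\|^2\geq6\|u\|^2,\qquad\|Dv\|^2\geq6\|v\|^2,\qquad\|\dv\xi\|^2\geq6\|\xi\|^2 .
\]
Bochner's formula gives $\|D\xi\|^2=\|\dv\xi\|^2-\|\xi\|^2$. Hence the second and third lines together are at least
\[
\tfrac23(2+V)\|\dv\xi\|^2+8\sqrt V\,(v-u,\dv\xi)\ \geq\ -\frac{24V}{2+V}\,\|v-u\|^2 .
\]
The whole sum is therefore at least
\[
G-\frac{V(16-4V)}{2+V}\,\|v-u\|^2,\qquad G:=(2+4V)\|u\|^2+(16-4V)\|v\|^2 .
\]
By the Cauchy--Schwarz inequality, $\|v-u\|^2\leq18\,G/\big((2+4V)(16-4V)\big)$. So the sum is at least
\[
\Big(1-\frac{9V}{(2+V)(1+2V)}\Big)G=\frac{2(1-V)^2}{(2+V)(1+2V)}\,G\ \geq\ 0 .
\]
It follows that $I(h)\geq\int_M|\nabla_{e_1}h|^2$. If this integral vanishes, then $|h|$ is independent of $r$, and $h/r\in L^2$ forces $h=0$.
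\end{proof}

\subsection{Non-trivial kernel}
If $h$ is spherically symmetric and trace-free, then $\xi,\zeta,k$ vanish and $u,v$ depend only on $r$. In that case
\begin{equation}\label{Irad}
\begin{aligned}
I(h)&=16\pi^2\int_1^\infty\Big\{r^2V(u'^2+2v'^2)+4V(v-u)^2+\frac{2v^2}{r^2V}-\frac4r(u^2-v^2)\Big\}dr,\\
\|h\|_{L^2}^2&=16\pi^2\int_1^\infty(u^2+2v^2)\,r^2\,dr .
\end{aligned}
\end{equation}

\begin{lemma}\label{lemma:neg}
On tensors with the above symmetries, the bottom of the $L^2$ spectrum of $\Delta_L$ is a simple eigenvalue $-\mu$, with $\mu\geq1/3$. Its eigentensor $H$ is spherically symmetric and has no zero in $r>1$. Moreover $H$ and its derivatives are $O(e^{-r/2})$.
\end{lemma}

\begin{proof}
For $u=r^{-2}$ and $v=0$, the two integrals in \eqref{Irad} are
\[
\int_1^\infty(8r^{-4}-12r^{-5})\,dr=-\tfrac13,\qquad\int_1^\infty r^{-2}dr=1 .
\]
The curvature tends to zero at infinity, so the essential spectrum lies in $[0,\infty)$. Hence the bottom of the spectrum is an eigenvalue $-\mu\leq-1/3$. By Lemma \ref{lemma:nonsph} its eigentensors are spherically symmetric and trace-free.

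Let $(u,v)$ represent one of them. The pair $(|u|,|v|)$ defines an $H^1$ tensor, since $\{r=1\}$ has codimension two. By \eqref{Irad} this tensor has the same norm and no larger value of $I$. So it too is an eigentensor, and $(|u|,|v|)$ is a smooth solution on $(1,\infty)$ of the linear Euler--Lagrange system. The first equation of that system is
\[
-(r^2V|u|')'+(4V-4/r+\mu r^2)\,|u|=4V|v| .
\]
Suppose that $u(r_0)=0$ with $r_0>1$. Then $|u|'=0$ and $|u|''\geq0$ at $r_0$. The equation gives $v(r_0)=0$, and hence $|v|'(r_0)=0$. All the Cauchy data vanish, which is impossible. So $u$ has no zero, and it follows that the eigenspace is one-dimensional.

Local elliptic estimates show that $H\to0$ at infinity. For large $r$, Kato's inequality gives $\Delta|H|\geq\frac14|H|$. The decay now follows from \eqref{barriers}, the maximum principle and Schauder estimates.
\end{proof}

\begin{lemma}\label{lemma:zero}
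If $h\in\mC^3_\delta$ is a tensor on $M$ with the above symmetries and $\Delta_Lh=0$, then $h=0$.
\end{lemma}

\begin{proof}
Since $\delta>1/2$, integration by parts shows that $I$ vanishes on each of the three parts of $h$. By Lemma \ref{lemma:nonsph}, $h$ is spherically symmetric and trace-free. On a Ricci-flat manifold $\nabla^*\nabla\dv h=\dv\Delta_Lh$, so $\dv h=0$ by the maximum principle. Therefore $\Ric(g_M+sh)=O(s^2)$ as $s\to0$.

We now linearize Birkhoff's theorem. For a metric $A\,d\tau^2+B\,dr^2+R^2g_{S^2}$ with coefficients depending on $r$, the derivatives of $AB/R'^2$ and of $R(1-R'^2/B)$ are linear combinations of components of the Ricci tensor. Here $A=V(1+sa)$, $B=(1+sb)/V$ and $R^2=r^2(1+sc)$. Taking the terms of order $s$, we find that
\[
a+b-(rc)'\qquad\text{and}\qquad\tfrac12c-(r-1)\big((rc)'-b\big)
\]
are constant. The first tends to zero at infinity, and $a+b=-2c$. Hence $c=Cr^{-3}$ for a constant $C$. The second then gives
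\[
a=\frac{c(r)-c(1)}{2(r-1)},\qquad\text{so that }a(1)=-\tfrac32C .
\]
But continuity of $h$ at $r=1$ requires $a(1)=b(1)$, so that $a(1)=-C$. Thus $C=0$ and $h=0$.
\end{proof}

\subsection{Multiple eigenvalues}\label{multiple}
From now on $\lm^*=(\mu,\dots,\mu)$ and $H_j=H\cos y_j\in\mX\cap\mY$. Note that
\begin{equation}\label{eig}
L_\lm H_j=(\lm_j-\mu)H_j .
\end{equation}

\begin{lemma}\label{lemma:kernel}
The kernel of $L_{\lm^*}\colon\mX\to\mY$ is $\mK=\Span\{H_1,\dots,H_p\}$. Its range is the $L^2$-orthogonal complement of $\mK$ in $\mY$.
\end{lemma}

\begin{proof}
Since $\mu>1/4$, Lemma \ref{lemma:rough} applies, and by uniqueness the inverse of $\nabla^*\nabla$ preserves admissibility. The curvature is $O(r^{-3})$, so $\Rc\colon\mX\to\mY$ is compact. Hence $L_{\lm^*}$ is Fredholm of index zero.

Let $L_{\lm^*}h=0$. The components with a torus index vanish by the maximum principle. The Fourier coefficients $h_n$, $n\in\Z^p$, of the others satisfy $(\Delta_L+\mu|n|^2)h_n=0$, as do their real and imaginary parts. By Lemma \ref{lemma:zero}, $h_0=0$. By Lemma \ref{lemma:neg}, $h_n=0$ when $|n|>1$, and $h_n$ is a multiple of $H$ when $|n|=1$. Admissibility now gives $h\in\mK$.

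Integration by parts shows that the range is orthogonal to $\mK$. Since the index is zero, it is the whole complement.
\end{proof}

\section{Lyapunov--Schmidt reduction}
Let $\Pi$ be the $L^2$-orthogonal projection onto $\mK$. It is bounded on $\mX$ and on $\mY$, because $H$ decays exponentially. We write
\[
h=\sum_j\e_jH_j+z,\qquad\e\in\R^p,\quad\Pi z=0,
\]
and split \eqref{F} into the auxiliary equation $(\Id-\Pi)F=0$ and the bifurcation equation $\Pi F=0$.

\begin{lemma}[Auxiliary equation]\label{lemma:aux}
For $(\e,\lm,\Om)$ near $(0,\lm^*,0)$ the auxiliary equation has a unique small solution $z(\e,\lm,\Om)$. It is an analytic function of its arguments, and:
\begin{itemize}
\item[(i)] $z$, $\pa_\e z$ and $\pa_\Om z$ vanish at $(0,\lm,0)$;
\item[(ii)] if $\e_j=0$, then $z$ is independent of $y_j$;
\item[(iii)] if $\Om=0$, then $z$ is real and spherically symmetric.
\end{itemize}
\end{lemma}

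\begin{proof}
Existence, uniqueness and analyticity follow from Lemma \ref{lemma:kernel} and the implicit function theorem. Then (i) follows from \eqref{lin} and \eqref{eig}.

Averaging over $y_j$ is a bounded projection on $\mX$ and $\mY$ which commutes with $L_{\lm^*}$ and $\Pi$. Also, $F$ preserves independence of $y_j$. So when $\e_j=0$ the implicit function theorem can be applied among tensors independent of $y_j$, and uniqueness gives (ii).

When $\Om=0$ the same argument applies to averaging over $SO(3)$. A spherically symmetric tensor has no $\tau\ph$ component, so if it is admissible it is real. This gives (iii).
\end{proof}

Define real-analytic functions $\Phi_j$ by
\[
\Pi F\Big(\sum_j\e_jH_j+z(\e,\lm,\Om),\,\lm,\,\Om\Big)=\sum_j\Phi_j(\e,\lm,\Om)\,H_j .
\]
Near $(0,\lm^*,0)$, equation \eqref{F} is now equivalent to $\Phi_1=\dots=\Phi_p=0$.

\section{Sheets bifurcating from a multiple eigenvalue}
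We follow the argument of \cite[Section 8]{BT}. If $\e_j=0$, then by Lemma \ref{lemma:aux}(ii) the tensor $h$ is independent of $y_j$. So is $F(h,\lm,\Om)$, which is therefore orthogonal to $H_j$. In other words,
\begin{equation}\label{key}
\Phi_j(\e,\lm,\Om)=0\quad\text{whenever }\e_j=0,
\end{equation}
whatever the values of the other amplitudes and of the parameters.

\begin{theorem}\label{thm:sheets}
Near $(0,\lm^*,0)$, the solution set of \eqref{F} is the union of $2^p$ analytic manifolds $\mS_\Lambda$ of dimension $p+1$, indexed by the subsets $\Lambda$ of $\{1,\dots,p\}$. On $\mS_\Lambda$, $\e_j=0$ for $j\notin\Lambda$, and
\[
(\e_j)_{j\in\Lambda},\qquad(\lm_j)_{j\notin\Lambda},\qquad\Om
\]
are coordinates. For $j\notin\Lambda$, the sheets $\mS_\Lambda$ and $\mS_{\Lambda\cup\{j\}}$ meet in a manifold of dimension $p$.

In particular, the sheet $\mS_{\{1,\dots,p\}}$ is given by an analytic function $\overline\lm(\e,\Om)$, with $\overline\lm(0,0)=\lm^*$, and by
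\begin{equation}\label{general}
h(\e,\Om)=\sum_j\e_jH\cos y_j+O(|\e|^2+\Om^2).
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{key}, $\Phi_j=\e_j\Psi_j$, where
\[
\Psi_j(\e,\lm,\Om)=\int_0^1(\pa_{\e_j}\Phi_j)(\e_1,\dots,s\e_j,\dots,\e_p,\lm,\Om)\,ds
\]
is analytic. By Lemma \ref{lemma:aux}(i) and \eqref{eig},
\[
\Psi_j(0,\lm,0)=\lm_j-\mu .
\]
Thus $\Psi(0,\lm^*,0)=0$, and $\pa_\lm\Psi(0,\lm^*,0)$ is the identity matrix. It follows that $(\e,\Psi,\Om)$ are local analytic coordinates. In them the solution set is the union of the coordinate subspaces
\[
\mS_\Lambda=\{\Psi_j=0\text{ for }j\in\Lambda,\quad\e_j=0\text{ for }j\notin\Lambda\}.
\]
The implicit function theorem solves the equations $\Psi_j=0$, $j\in\Lambda$, for $(\lm_j)_{j\in\Lambda}$, which gives the stated coordinates. Finally, \eqref{general} follows from Lemma \ref{lemma:aux}(i).
\end{proof}

\section{Killing fields of the general solutions}
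Let $\bg(\e,\Om)$ be the black hole which Lemma \ref{lemma:wick} associates with \eqref{general}. It is clear that $\pa_{y_j}$ is not Killing when $\e_j\neq0$. We must also exclude Killing fields which are not visible in our coordinates.

We work on the compact set $U=\{|t|\leq1,\ 2\leq r\leq3\}\subset\mE$. As an element of $C^2(U)$, $\bg(\e,\Om)$ depends smoothly on $(\e,\Om)$. The metric $\bg_0=\bg(0,0)$ is the product of the Schwarzschild metric and a flat torus, and $H$ now denotes the Lorentzian form of the eigentensor. Let $\mathfrak{so}(3)$ be the rotation fields of the $(\theta,\ph)$-sphere, and let $\mathfrak m$ be the orthogonal complement of $\pa_\ph$ in it. Put
\[
\mathfrak k_0=\R\,\pa_t\oplus\mathfrak{so}(3)\oplus\Span\{\pa_{y_1},\dots,\pa_{y_p}\}.
\]
Indices are lowered with $\bg_0$, and the product of two 1-forms is the symmetric one.

\begin{lemma}\label{lemma:notgauge}
Suppose that $Z$ is a $C^2$ vector field on $U$, that $b\in\R^p$ and $J\in\mathfrak m$, and that
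\begin{equation}\label{gaugeeq}
\mL_Z\bg_0=\sum_jb_jH\sin y_j-2\omega\,dt\,[J,\pa_\ph]^\flat .
\end{equation}
Then $b=0$, $J=0$ and $Z\in\mathfrak k_0$.
\end{lemma}

\begin{proof}
Let $\nu$ denote a Schwarzschild index. The right side has no component with a torus index, so
\[
\pa_{y_j}Z_j=0,\qquad\pa_{y_j}Z_\nu+\pa_\nu Z_j=0 .
\]
Hence $\pa_{y_j}^2Z_\nu=0$, and by periodicity $Z_\nu$ is independent of $y$. Then so are the Schwarzschild components of $\mL_Z\bg_0$. Since $H\neq0$ on $U$, this gives $b=0$.

Let $J'=[J,\pa_\ph]$. For $\nu\in\{t,r\}$ we have $\nabla_\nu J'=r^{-1}(\pa_\nu r)J'$, and so
\[
(\mL_Z\bg_0)(\pa_\nu,J')=r^2\,\pa_\nu\big(r^{-2}\bg_0(Z,J')\big)+J'\big(\bg_0(Z,\pa_\nu)\big).
\]
Let $f(t,r)$ be the mean of $r^{-2}\bg_0(Z,J')$ over $S^2\times\T^p$, and let $C$ be the mean of $g_{S^2}(J',J')$. The last term above has mean zero, so \eqref{gaugeeq} gives
\[
\pa_tf=-C\,\omega(r),\qquad\pa_rf=0 .
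\]
Since $\omega$ is not constant, $C=0$. Thus $J'=0$, and $J=0$ because $J\in\mathfrak m$.

Now $(Z_\nu)$ is a Killing field of the Schwarzschild metric, so it belongs to $\R\,\pa_t\oplus\mathfrak{so}(3)$. Also $\pa_\nu Z_j=0$, so $(Z_j)$ is a Killing field of the flat torus and is constant.
\end{proof}

\begin{theorem}\label{thm:main}
Let $p\geq1$. For all $(\e,\Om)$ near zero in $\R^p\times\R$, $\bg(\e,\Om)$ is a stationary Kaluza--Klein black hole of dimension $4+p$. Its horizon has cross-section $S^2\times\T^p$, surface gravity $1/2$ and angular velocity $\Om$. The Killing fields of its exterior are spanned by
\[
\pa_t,\qquad\pa_\ph,\qquad\text{those }\pa_{y_j}\text{ for which }\e_j=0,\qquad\text{and, if }\Om=0,\ \mathfrak{so}(3).
\]
In particular, when $\e_1\cdots\e_p\neq0$:
\begin{itemize}
\item[(a)] if $\Om\neq0$, the black hole rotates and its Killing algebra has dimension exactly two;
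\item[(b)] if $\Om=0$, it is static and its Killing algebra is $\R\oplus\mathfrak{so}(3)$.
\end{itemize}
\end{theorem}

\begin{proof}
Existence is given by Theorem \ref{thm:sheets} and Lemma \ref{lemma:wick}. The listed fields are Killing by Lemmas \ref{lemma:wick} and \ref{lemma:aux}. When $\Om=0$ there is no $t\ph$ component, so the metric is static. It remains to show that there are no other Killing fields.

We divide by the amplitudes once more. The tensor $\mL_{\pa_{y_j}}\bg$ vanishes when $\e_j=0$, and for $J\in\mathfrak m$ the tensor $\mL_J\bg$ vanishes when $\Om=0$. Therefore
\[
\mL_{\pa_{y_j}}\bg=\e_j\,A_j(\e,\Om),\qquad\mL_J\bg=\Om\,B(\e,\Om)J,
\]
where $A_j$ and the linear map $B$ take values in $C^1(U)$ and are continuous in $(\e,\Om)$. By \eqref{general} and the definition of $P$,
\[
\pa_{\e_j}\bg(0,0)=H\cos y_j,\qquad\pa_\Om\bg(0,0)=2\omega\,dt\,\pa_\ph^\flat,
\]
up to constant multiples of the $dy_i^2$, which $\mathfrak k_0$ preserves. Hence
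\[
A_j(0,0)=-H\sin y_j,\qquad B(0,0)J=2\omega\,dt\,[J,\pa_\ph]^\flat .
\]
Let $\mZ$ be a closed complement of $\mathfrak k_0$ in the $C^2$ vector fields on $U$. Define
\[
\mT_{\e,\Om}\colon\R^p\times\mathfrak m\times\mZ\to C^1(U),\qquad
\mT_{\e,\Om}(b,J,Z)=\sum_jb_jA_j+BJ+\mL_Z\bg .
\]
This operator is norm-continuous in $(\e,\Om)$, and $\mT_{0,0}$ is injective by Lemma \ref{lemma:notgauge}.

By the Ricci identity, the second covariant derivatives of any vector field $Z$ are linear combinations of first derivatives of $\mL_Z\bg_0$ and of the curvature applied to $Z$. Thus
\[
\|Z\|_{C^2}\leq C\big(\|\mL_Z\bg_0\|_{C^1}+\|Z\|_{C^1}\big).
\]
Since $C^2(U)$ is compactly embedded in $C^1(U)$, the injective operator $\mT_{0,0}$ is bounded below. So $\mT_{\e,\Om}$ is injective for all small $(\e,\Om)$.

Now let $K$ be a Killing field of $\bg(\e,\Om)$ on $\mE$. On $U$ write
\[
K=c\,\pa_t+c'\pa_\ph+\sum_jc_j\pa_{y_j}+J+Z,\qquad J\in\mathfrak m,\quad Z\in\mZ .
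\]
Then
\[
0=\mL_K\bg=\mT_{\e,\Om}\big((c_j\e_j)_j,\ \Om J,\ Z\big).
\]
Hence $Z=0$, $\Om J=0$, and $c_j\e_j=0$ for every $j$. So $K$ agrees on $U$ with a combination of the listed fields. Two Killing fields which agree on an open subset of the connected manifold $\mE$ are equal, and the proof is complete.
\end{proof}

\begin{remark*}
For $p=1$, the solutions in (b) are non-uniform black strings. For every $p$, the product of a slowly rotating Kerr metric with a torus can be given the same side lengths, surface gravity and angular velocity as $\bg(\e,\Om)$. So these data and the topology of the horizon do not determine a stationary vacuum black hole.
\qed\end{remark*}

\begin{remark*}
The analysis is local. It says nothing about the stability of these black holes or about the continuation of the sheets to large amplitude. It also depends on the side lengths being free parameters, and so it does not reach the asymptotically flat setting in which the conjecture of \cite{Reall} was first stated.
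\qed\end{remark*}

\end{document}
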